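# The 3/2 law for symmetric random walks on nonamenable groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $p_n$ be the transition probabilities of a symmetric, irreducible, aperiodic random walk on a countable nonamenable group, with spectral radius $\rho$. We prove that $n^{3/2}\rho^{-n}p_n(e,x)$ always converges to a finite limit, and we identify the limit. No geometric or moment assumption is needed. The bound $p_n\le C\rho^nn^{-3/2}$ also holds on transitive graphs, which proves a folklore conjecture. As applications, we prove a conjecture of Dussaule, Peigné and Tapie on relatively hyperbolic groups. We also show that every finitely generated acylindrically hyperbolic group carries an open set of finitely supported symmetric walks with $p_n(e,e)\sim c\rho^nn^{-3/2}$, $c>0$.

## 1. Introduction

Let $\mu$ be a symmetric probability measure on a countable group $\Gamma$. We assume that $\mu$ is *admissible*, meaning that its support generates $\Gamma$. Put $p_n(x,y)=\mu^{*n}(x^{-1}y)$ and $\rho=\limsup p_n(e,e)^{1/n}$. By Kesten's theorem, $\rho<1$ exactly when $\Gamma$ is nonamenable. The local limit problem asks for the behaviour of $\rho^{-n}p_n$.

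### Previous results

- **Hyperbolic groups.** For finitely supported aperiodic $\mu$, one has $p_n(e,x)\sim C_x\rho^nn^{-3/2}$ on free groups (Lalley [La]), on cocompact Fuchsian groups (Gouëzel–Lalley [GL]), and on all non-elementary hyperbolic groups (Gouëzel [G1]). The last result extends to superexponential tails [G2].
- **Relatively hyperbolic groups.** Dussaule proved the same asymptotics for spectrally non-degenerate walks [D2]. For the larger class of spectrally positive recurrent walks he proved $p_n(e,e)\asymp\rho^nn^{-3/2}$ [D1]. Dussaule, Peigné and Tapie [DPT1] conjectured that exact asymptotics hold on this whole class.
- **Other exponents.** Faster decay occurs on some free products [Ca, DPT2]. For virtually nilpotent parabolic subgroups, Dussaule [D3] classified $\rho^{-n}p_n(e,e)$ up to bounded factors. The possibilities are $n^{-3/2}$, $n^{-3/2}(\log n)^{-1/2}$, $n^{-5/3}$, and $n^{-d/2}$ with $d\ge5$.
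- **General groups and graphs.** The known general bound is $\rho^{-n}p_n=o(1/n)$. A folklore conjecture, recorded by Tang [T, Conjecture 1.1], says that $\rho^{-n}p_n=O(n^{-3/2})$ for simple random walk on every transient transitive graph. The amenable case is classical (see [T, §1.1]). Tang proved the conjecture for graphs with a closed, transitive, amenable, nonunimodular group of automorphisms.

### New results

**Theorem A.** *Let $P$ be a symmetric irreducible Markov kernel on a countable set, invariant under a transitive group of permutations, with spectral radius $\rho<1$. There is $C<\infty$ such that, for all $x,y$ and $n\ge1$,*
$$P^n(x,y)\le C\rho^nn^{-3/2}.$$
*In particular, the folklore conjecture is true.*

The exponent is attained on trees. On groups, the limit at this scale always exists. Let $\mathrm{per}\in\{1,2\}$ be the period of the walk. When it is $2$, limits involving $p_n(e,x)$ are taken along those $n$ that have the parity of $x$.

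**Theorem B.** *Let $\mu$ be any symmetric admissible probability measure on a countable nonamenable group. For every $x$, the limit*
$$\omega(x)=\lim_{n\to\infty}\frac{n^{3/2}\,p_n(e,x)}{\mathrm{per}\cdot\rho^{n}}$$
*exists and is finite. Either $\omega\equiv0$, or $\omega$ is everywhere positive.*

Formula (5.1) gives $\omega$ and determines when it vanishes. Theorem B turns any lower bound of order $\rho^nn^{-3/2}$, even along a subsequence, into exact asymptotics. This settles the conjecture of [DPT1], with arbitrary parabolic subgroups.

**Corollary C.** *Let $\mu$ be a finitely supported, symmetric, admissible, spectrally positive recurrent measure on a non-elementary relatively hyperbolic group. Then $p_n(e,x)\sim C_x\rho^nn^{-3/2}$ with $C_x>0$.*

*Proof.* By [D1, Theorem 1.4], $p_{2n}(e,e)\asymp\rho^{2n}n^{-3/2}$. Hence $\omega(e)>0$. ∎

**Theorem D.** *Let $\Gamma$ be a finitely generated acylindrically hyperbolic group. There is a finitely supported symmetric probability measure $\mu_0$ with the following property. For every finite symmetric generating set $S\supset\operatorname{supp}\mu_0$ there is $\delta>0$ such that every symmetric admissible $\mu$ supported in $S$ with $\|\mu-\mu_0\|_1\le\delta$ satisfies*
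$$p_n(e,x)\sim C_x\rho^nn^{-3/2},\qquad C_x>0 .$$

Theorem D applies to mapping class groups of closed surfaces of genus at least $2$, and to $\mathrm{Out}(F_N)$ for $N\ge3$. To our knowledge, no local limit theorem was known on these groups. Some restriction on $\mu$ is necessary in general, by Cartwright's examples on $\mathbb Z^d*\mathbb Z^d$ [Ca].

When $\omega\equiv0$, we obtain $p_n=o(\rho^nn^{-3/2})$ but not the true order. In particular, we do not sharpen the other regimes of [D3].

### Method

The pointwise square of the Green function at the spectral radius is a multiple of the Green function of a second symmetric random walk (Section 2). For finite matrices this goes back to the theorem that Hadamard powers of inverse M-matrices are inverse M-matrices [Ch, DMS]. We prove the infinite version that we need.

The second walk has a spectral gap, and this gives Theorem A (Section 3). Its Poisson boundary takes the place of the Gromov boundary with its Patterson–Sullivan measure. On that boundary we use ideas of Naïm [N] and of Kipnis–Varadhan [KV] to prove Theorem B (Sections 4 and 5). Section 6 proves Theorem D.

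## 2. The square of the Green function

In Sections 2 and 3, $P$ is a kernel on a set $V$ as in Theorem A, and $o\in V$ is a base point. Put $Q=P/\rho$. This is a self-adjoint operator of norm $1$ on $\ell^2(V)$, and $1$ lies in its spectrum. For $\lambda\ge0$ put
$$G_\lambda(x,y)=\sum_{n\ge0}(1+\lambda)^{-n-1}Q^n(x,y),\qquad G_\lambda(x)=G_\lambda(x,o),\qquad g_\lambda=G_\lambda(o).$$
For $\lambda>0$, this is the kernel of $(1+\lambda-Q)^{-1}$. We omit the index when $\lambda=0$, and set
$$F(x)=G(x)/g,\qquad B_\lambda=\sum_xG_\lambda(x)^2 .$$

A function $u:V\to[0,\infty)$ is *$\lambda$-superharmonic* if $Qu\le(1+\lambda)u$. The words *superharmonic* and *harmonic*, used alone, mean $Qu\le u$ and $Qu=u$. The letter $C$ denotes constants that may change from line to line.

**Lemma 2.1.** *Let $S$ be a finite set on which $P(o,\cdot)>0$, with $P(o,S)>\rho$. Then*
$$g\le\Big[(P(o,S)-\rho)\min_{y\in S}P(o,y)\Big]^{-1}.$$
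*Moreover $0<G(x,y)\le g$, $\;G(x,y)G(y,z)\le g\,G(x,z)$, and $G(x)\to0$ as $x\to\infty$.*

*Proof.* Let $\lambda>0$. The kernel $G_\lambda$ is positive definite with constant diagonal, so $F_\lambda(y):=G_\lambda(y)/g_\lambda\le1$. The Green function of paths avoiding $o$ is
$$G'_\lambda(y,z)=G_\lambda(y,z)-g_\lambda F_\lambda(y)F_\lambda(z)\ge0.$$
Decomposing loops at their visits to $o$ gives
$$0<1/g_\lambda=1+\lambda-Q(o,o)-\sum_{y,z}Q(o,y)G'_\lambda(y,z)Q(z,o).$$
Keeping only the terms $y=z\in S$, we get
$$g_\lambda\sum_{y\in S}P(o,y)^2(1-F_\lambda(y))\le1+\lambda.$$
Also $\sum_yP(o,y)F_\lambda(y)\le\rho(1+\lambda)$. Letting $\lambda\to0$ gives the bound on $g$, and also $G\le g$.

The product inequality follows by counting only the paths from $x$ to $z$ that visit $y$. Finally, $G-G_\lambda$ is a positive semidefinite kernel with constant diagonal, so $G(x)\le G_\lambda(x)+g-g_\lambda$. Since $G_\lambda\in\ell^2$ and $g_\lambda\to g$, we get $G(x)\to0$. ∎

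**Lemma 2.2.** *Let $\lambda\ge0$ and $H(x,y)=G_\lambda(x,y)^2$. Let $H_A$ be the restriction of $H$ to a finite set $A$. Then $H_A\ge(2+\lambda)^{-2}I$ as a quadratic form. If $u,v$ are $\lambda$-superharmonic and $m=H_A^{-1}(uv|_A)$, then*
$$m\ge0\qquad\text{and}\qquad Hm\le uv\ \text{ on }V .$$

*Proof.* The first claim follows from $G_\lambda\ge(2+\lambda)^{-1}I$ and the Schur product theorem.

For the second, let $m$ minimize $\langle m,Hm\rangle-2\langle m,uv\rangle$ among nonnegative functions supported in $A$. Let $A'$ be its support. The first-order conditions give $Hm\ge uv$ on $A$, with equality on $A'$. It therefore suffices to show that this minimizer satisfies $Hm\le uv$ everywhere.

Let $E(x,z)$ be the first-entrance kernel of $Q/(1+\lambda)$ into $A'$, with entrance at time $0$ allowed. Then $Eu\le u$ and $Ev\le v$. For $y\in A'$ we have $G_\lambda(x,y)=\sum_zE(x,z)G_\lambda(z,y)$. Minkowski's inequality and then Cauchy–Schwarz give
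$$\sqrt{Hm(x)}=\|G_\lambda(x,\cdot)\|_{\ell^2(m)}\le\sum_{z\in A'}E(x,z)\sqrt{Hm(z)}=\sum_{z\in A'}E(x,z)\sqrt{u(z)v(z)}\le\sqrt{u(x)v(x)}.\qquad∎$$

From now on, $H(x,y)=G(x,y)^2$.

**Proposition 2.3.** *There are $a>0$ and a symmetric, invariant, irreducible, substochastic kernel $\kappa$ on $V$ such that:*

1. *$G(x,y)^2=a\sum_{n\ge0}\kappa^n(x,y)$;*
2. *$\kappa(uv)\le uv$ whenever $u$ and $v$ are superharmonic;*
3. *$r:=\|\kappa\|_{\ell^2\to\ell^2}<1$.*

*Proof.* For finite $A$, put $M_A=H_A^{-1}$, extended by zero. Lemma 2.2 gives $M_A(uv)\ge0$ and $0<M_A(x,x)\le4$ for $x\in A$. We need two more sign properties.

*The off-diagonal entries of $M_A$ are nonpositive.* Apply Lemma 2.2 to the set $A\setminus\{x\}$ with $u=v=G(\cdot,x)$. We obtain $m\ge0$ on $A\setminus\{x\}$ with $H_A(\mathbf 1_x-m)=c\mathbf 1_x$. Here $c>0$ because $H_A$ is positive definite. Thus $M_A\mathbf 1_x=(\mathbf 1_x-m)/c$.

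*The row sums of $M_A$ are nonnegative.* For $\lambda>0$, transitivity gives $1=B_\lambda^{-1}\sum_yG_\lambda(\cdot,y)^2$. Apply Lemma 2.2 to each term. It shows that the inverse of $(G_\lambda(x,y)^2)_{x,y\in A}$ has nonnegative row sums. Now let $\lambda\to0$.

These properties give $\sum_y|M_A(x,y)|\le8$. If $A'=A\cup\{z\}$ with $z\notin A$, then for $x,y\in A$ the Schur complement formula gives
$$M_A(x,y)=M_{A'}(x,y)-\frac{M_{A'}(x,z)M_{A'}(z,y)}{M_{A'}(z,z)}\le M_{A'}(x,y).$$
So $M_A$ converges entrywise along the directed family of finite sets. The limit $M$ is symmetric and invariant. Write $M=a^{-1}(I-\kappa)$, where $\kappa\ge0$ has zero diagonal. Fatou's lemma gives $\kappa1\le1$ and assertion 2.

The rows of $M_A$ are bounded in $\ell^1$, and $H(\cdot,z)$ vanishes at infinity. Hence the identity $M_AH_A=I$ passes to the limit and gives $H=aI+\kappa H$. Iterating,
$$H=a\sum_{n<N}\kappa^n+\kappa^NH .$$
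Thus $\sum_n\kappa^n$ converges, and $\kappa^N\to0$ entrywise. Since $\kappa$ is substochastic and $H(\cdot,z)$ vanishes at infinity, $\kappa^NH\to0$ entrywise. This proves assertion 1. Irreducibility follows from $H>0$.

Suppose that $r=1$. Then there are unit vectors $f_k$ with $\|f_k-\kappa f_k\|\to0$. For each $n$ it follows that
$$\sum_{x,y}\kappa^n(x,y)(f_k(x)-f_k(y))^2\to0.$$
The symmetric invariant kernels $P_N=\min(P,\,N\sum_{n\le N}\kappa^n)$ increase to $P$. Their row sums are $1-\varepsilon_N$, with $\varepsilon_N\to0$. Therefore
$$\limsup_k\sum_{x,y}P(x,y)(f_k(x)-f_k(y))^2\le4\varepsilon_N$$
for every $N$. This forces $\rho=1$, a contradiction. ∎

## 3. Proof of Theorem A

Let $(Z_n)$ be the $\kappa$-walk from $o$. It is killed if $\kappa$ is not stochastic, and functions are taken to vanish after killing. By Proposition 2.3,
$$\mathbb E\,G(Z_n)^2=a\sum_{k\ge n}\kappa^k(o,o)\le Cr^n .$$
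Jensen's inequality gives
$$\mathbb E\,F(Z_n)^\alpha\le Cr^{\alpha n/2}\qquad(0<\alpha\le2).\tag{3.1}$$
Hence, for $0<\alpha\le1$,
$$\Sigma(\alpha):=\sum_xG(x)^2F(x)^{2\alpha}=a\sum_n\mathbb E\,F(Z_n)^{2\alpha}\le C/\alpha .\tag{3.2}$$
In particular, $G\in\ell^p$ for every $p>2$.

The next lemma is an Agmon-type estimate.

**Lemma 3.1.** *For $\lambda>0$ and $0<\alpha\le1$,*
$$\lambda\,\|(1-F^\alpha)G_\lambda\|_2^2\le\alpha^2\,\Sigma(\alpha)/\rho .$$

*Proof.* Put $\psi=1-F^\alpha$ and $f=\psi G_\lambda$. We have $\psi(o)=0$, and $(1+\lambda)G_\lambda=QG_\lambda$ away from $o$. Therefore
$$\lambda\|f\|^2\le\langle f,(1+\lambda-Q)f\rangle=\tfrac12\sum_{x,y}Q(x,y)G_\lambda(x)G_\lambda(y)(\psi(x)-\psi(y))^2 .$$
Bound $G_\lambda$ by $G$. If $G(y)=tG(x)$ with $t\le1$, then
$$G(x)G(y)(\psi(x)-\psi(y))^2=G(x)^2F(x)^{2\alpha}\,t(1-t^\alpha)^2 ,$$
and $t(1-t^\alpha)^2\le\alpha^2t\log^2t\le\alpha^2$. Now use the symmetry in $x,y$ and $\sum_yQ(x,y)=1/\rho$. ∎

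Write $G_\lambda=F^\alpha G_\lambda+(1-F^\alpha)G_\lambda$ and take $\alpha=\sqrt\lambda$. We obtain
$$B_\lambda\le C\,\Sigma(\sqrt\lambda)\le C\lambda^{-1/2}\qquad(0<\lambda\le1).\tag{3.3}$$
On the other hand,
$$B_\lambda=\sum_k(k+1)(1+\lambda)^{-k-2}Q^k(o,o),$$
and $Q^{2k}(o,o)=\|Q^k\mathbf 1_o\|^2$ is nonincreasing in $k$. Keeping the terms of even index at most $2n$ gives
$$n^2Q^{2n}(o,o)\le CB_{1/n}\le C\sqrt n .$$
By Cauchy–Schwarz and transitivity, $Q^{2n}(x,y)$ and $Q^{2n+1}(x,y)$ are both at most $Q^{2n}(o,o)$. This proves Theorem A. ∎

## 4. The boundary of the second walk

From now on $V=\Gamma$ and $o=e$. We write $Q(s)=Q(e,s)$ and $\kappa(s)=\kappa(e,s)$. If $\kappa(\Gamma)<1$, then $\sum_xG(x)^2<\infty$ and $B_\lambda$ is bounded. **In this section we assume that $\kappa$ is a probability measure.**

### 4.1. Martin kernels

Put $K_y(x)=G(x,y)/G(y)$. The Martin kernel of $\kappa$ is $K_y^2$. So $y\mapsto K_y(x)$ extends continuously to the Martin compactification of $\kappa$. For every point $\zeta$ of that compactification,
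$$F(x)\le K_\zeta(x)\le1/F(x),\qquad K_\zeta(xy)=K_\zeta(x)K_{x^{-1}\zeta}(y).\tag{4.1}$$

We use the following standard facts about transient irreducible walks; see [W1, §24] and [W2, Chapter 7].

- The $\kappa$-walk from $e$ converges almost surely to a boundary point. Its law $\nu$ is ergodic under $\Gamma$, and $\frac{d(x\nu)}{d\nu}(\zeta)=K_\zeta(x)^2$.
- For $\nu$-a.e. $\zeta$, the function $K_\zeta^2$ is minimal $\kappa$-harmonic.
- Conditioned on its limit being $\zeta$, the walk is the Doob transform of $\kappa$ by $K_\zeta^2$. For this chain, shift-invariant events have probability $0$ or $1$.

In particular, for measurable $f\ge0$,
$$\int f(x^{-1}\zeta)K_\zeta(x)\,d\nu(\zeta)=\int f(\zeta)K_\zeta(x^{-1})\,d\nu(\zeta).\tag{4.2}$$

Put $\phi_\lambda(x)=G_\lambda(x)/G(x)\in(0,1]$.

**Lemma 4.1.** *For $\nu$-a.e. $\zeta$, the function $K_\zeta$ is harmonic. Moreover, whenever $x_k\to\zeta$ and $\lambda_k\to0$,*
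$$\frac{G_{\lambda_k}(z,x_k)}{G(z,x_k)}-\phi_{\lambda_k}(x_k)\longrightarrow0\qquad\text{for every }z\in\Gamma .$$

*Proof.* By Fatou's lemma, $K_\zeta$ is superharmonic. Suppose that $K_\zeta=u+v$ with $u,v$ superharmonic. By Proposition 2.3, $uK_\zeta$ and $vK_\zeta$ are $\kappa$-superharmonic. Their sum is minimal $\kappa$-harmonic, so $u=u(e)K_\zeta$. Thus $K_\zeta$ is extremal among superharmonic functions.

If $K_\zeta$ were not harmonic at $y$, the Riesz decomposition and extremality would make it proportional to $G(\cdot,y)$. This is impossible, because $G(\cdot,y)^2$ is not $\kappa$-harmonic.

Let $u$ be a subsequential pointwise limit of $G_{\lambda_k}(\cdot,x_k)/G(x_k)$. We have $QG_\lambda\le(1+\lambda)G_\lambda$ and $(1-Q)(G-G_\lambda)=\lambda G_\lambda\ge0$. By Fatou's lemma, both $u$ and $K_\zeta-u$ are superharmonic. Hence $u=u(e)K_\zeta$, which proves the last claim. ∎

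Since $\sum_sQ(s)K_\zeta(s)=1$ and $\sum_sQ(s)=1/\rho$, the functions $\zeta\mapsto K_\zeta(s)$, for $s\in\operatorname{supp}\mu$, cannot all equal $1$ almost everywhere. Each has norm $1$ in $L^2(\nu)$, so one of them is nonconstant. Hence $\nu$ is not $\Gamma$-invariant, and
$$v_0:=\sum_sQ(s)\operatorname{Var}_\nu\!\Big(\sqrt{K_\zeta(s)}\Big)>0 .\tag{4.3}$$

### 4.2. The two-sided walk

Extend the $\kappa$-walk to $(Z_n)_{n\in\mathbb Z}$, with $Z_0=e$ and independent increments. By symmetry, $(Z_n)_{n\ge0}$ and $(Z_{-n})_{n\ge0}$ are independent $\kappa$-walks. Call their limits $\xi$ and $\eta$ respectively. The shift $T$ of the increments is ergodic, and
$$Z_n\circ T=Z_1^{-1}Z_{n+1},\qquad \xi\circ T^n=Z_n^{-1}\xi.$$

Define
$$h=\mathbb E\log K_\xi(Z_1)=\sum_x\kappa(x)\int K_\zeta(x)^2\log K_\zeta(x)\,d\nu(\zeta).$$
The negative part is integrable, since $t^2\log t$ is bounded below. The number $2h$ is the $\kappa$-average of the relative entropies of $x\nu$ with respect to $\nu$. As $\nu$ is not invariant, $h\in(0,\infty]$. By (4.1) and Birkhoff's theorem,
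$$n^{-1}\log K_\xi(Z_{-n})\longrightarrow-h\qquad\text{a.s.}\tag{4.4}$$

Let $\mathbf P^\zeta_x$ be the law of the Markov chain $(X_k)$ that starts at $x$ and has transition probabilities $Q(y,z)K_\zeta(z)/K_\zeta(y)$. Its Green function is $G(y,z)K_\zeta(z)/K_\zeta(y)$. So it is transient, and
$$\mathbf P_y^\zeta(X\text{ visits }z)\le K_\zeta(z)/K_\zeta(y).\tag{4.5}$$
For a finite set $A$, put $u_A(x)=\mathbf P_x^\xi(X\text{ visits }A)$.

The first assertion of the next lemma is a form of Naïm's fine limit theorem [N].

**Lemma 4.2.** *Almost surely, the limit*
$$\theta=\lim_{n\to\infty}K_\xi(Z_{-n})/G(Z_{-n})\in(0,\infty]$$
*exists. The event $\{\theta<\infty\}$ has probability $0$ or $1$. If it has probability $1$, then almost surely*
$$\sup_{A\text{ finite}}\ \liminf_{n\to\infty}u_A(Z_{-n})=1 .\tag{4.6}$$

*Proof.* Condition on $\xi$ and $\eta$. Then $(Z_{-n})$ is the Doob transform of $\kappa$ by $K_\eta^2$. Put
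$$q=K_\xi^2/G^2,\qquad m_A=H_A^{-1}(K_\xi^2|_A),\qquad\Theta_A=\langle m_A,K_\eta^2\rangle,\qquad\Theta=\sup_A\Theta_A>0 .$$
The function $u_AK_\xi$ is superharmonic and equals $K_\xi$ on $A$. Lemma 2.2 gives $Hm_A\le u_A^2K_\xi^2$. Dividing by $G^2$,
$$u_A(x)^2q(x)\ge\sum_{y\in A}m_A(y)K_x(y)^2\longrightarrow\Theta_A\qquad\text{as }x\to\eta .\tag{4.7}$$
In particular, $\liminf q(Z_{-n})\ge\Theta$.

For the opposite inequality, assume $\Theta<\infty$. For $y\in A$, let $e_A(y)$ be $a^{-1}K_\eta(y)^2$ times the probability that the conditioned $\kappa$-walk from $y$ never returns to $A$. Started at $x$, this walk makes its last visit to $A$ at $y$ with probability $H(x,y)e_A(y)/K_\eta(x)^2$. Summing over $y$ shows that $H_Ae_A=K_\eta^2$ on $A$. Therefore
$$\Theta_A=\langle K_\xi^2,e_A\rangle=\sum_{y\in A}q(y)H(e,y)e_A(y)\ge\Big(\min_Aq\Big)\,\mathbb P\big((Z_{-n})\text{ visits }A\mid\xi,\eta\big).$$
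Let $A$ increase to $\{q>\Theta+\varepsilon\}$. We find that this set is visited with probability at most $\Theta/(\Theta+\varepsilon)<1$. By the zero–one law, it is almost surely visited only finitely often. Hence $q(Z_{-n})\to\Theta$.

Thus $\theta=\sqrt\Theta$ exists, and (4.7) gives (4.6) when $\Theta<\infty$. Finally, $\theta\circ T=\theta/(K_\xi(Z_1)K_\eta(Z_1))$. So the event $\{\theta<\infty\}$ is $T$-invariant. ∎

### 4.3. An invariance principle

Consider the probability measure $\mathfrak m(d\zeta,s)=\nu(d\zeta)\,Q(s)K_\zeta(s)$. By (4.2), it is invariant under the involution $(\zeta,s)\mapsto(s^{-1}\zeta,s^{-1})$.

The function $f_0(\zeta,s)=\log K_\zeta(s)$ is odd under this involution. It lies in $L^2(\mathfrak m)$ for every $\mu$, because $t\log^2t\le C(1+t^2)$ and $\int K_\zeta(s)^2d\nu=1$. For bounded measurable $\chi$, put $\nabla\chi(\zeta,s)=\chi(s^{-1}\zeta)-\chi(\zeta)$. Define
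$$\sigma=\inf_\chi\|f_0+\nabla\chi\|_{L^2(\mathfrak m)}\in[0,\infty).$$
Below, $e^{-y/\sigma}$ means $0$ if $\sigma=0$ or $y=\infty$.

**Lemma 4.3.** *Fix $y>0$, and let $\tau$ be the first $k$ with $\log K_\zeta(X_k)\ge y/\sqrt\lambda$. As $\lambda\to0$,*
$$\mathbf E_e^\zeta\big[(1+\lambda)^{-\tau}\big]\longrightarrow e^{-\sqrt2\,y/\sigma}\qquad\text{in }\nu\text{-probability}.$$

*Proof.* We follow the method of [KV, DFGW], using the forward–backward martingale decomposition of Lyons and Zheng.

Sample $\zeta$ from $\nu$, and put $\zeta_k=X_k^{-1}\zeta$ and $s_k=X_{k-1}^{-1}X_k$. The chain $(\zeta_k)$, together with its steps, is stationary and reversible by the symmetry of $\mathfrak m$. It is ergodic because $\nu$ is ergodic and $\mu$ is admissible.

For odd $f\in L^2(\mathfrak m)$, put
$$f^{(i)}=f(\zeta_{i-1},s_i),\qquad \mathcal S_k(f)=\sum_{i\le k}f^{(i)},\qquad \bar f(\zeta)=\sum_sQ(s)K_\zeta(s)f(\zeta,s).$$
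Then
$$2\mathcal S_k(f)=\sum_{i\le k}\big(f^{(i)}-\bar f(\zeta_{i-1})\big)+\sum_{i\le k}\big(f^{(i)}+\bar f(\zeta_i)\big)+\bar f(\zeta_0)-\bar f(\zeta_k).$$
The terms of the first sum are martingale differences. Those of the second are martingale differences in reversed time. Doob's inequality gives
$$\mathbb E\max_{k\le n}\mathcal S_k(f)^2\le Cn\|f\|_2^2 .\tag{4.8}$$

Write $f_0=f_1+f_2$, where $f_2$ lies in the closure of the gradients and $f_1$ is orthogonal to them. Both are odd, and $\|f_1\|_2=\sigma$. The sums $\mathcal S_k(\nabla\chi)$ are bounded, so (4.8) gives $n^{-1/2}\max_{k\le n}|\mathcal S_k(f_2)|\to0$ in $L^2$.

Since $0=\langle f_1,\nabla\chi\rangle=-2\int\bar f_1\chi\,d\nu$ for all $\chi$, the process $\mathcal S_k(f_1)$ is a martingale. For $\nu$-a.e. $\zeta$, the ergodic theorem verifies the variance and Lindeberg conditions of the martingale invariance principle under $\mathbf P_e^\zeta$.

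Now $\mathcal S_k(f_0)=\log K_\zeta(X_k)$. So the law under $\mathbf P^\zeta_e$ of the process $t\mapsto\sqrt\lambda\log K_\zeta(X_{\lfloor t/\lambda\rfloor})$ converges, in $\nu$-probability, to Brownian motion with variance $\sigma^2$. The hitting time $\tau_y$ of $y$ by this Brownian motion satisfies $\mathbb Ee^{-\tau_y}=e^{-\sqrt2y/\sigma}$. ∎

## 5. Proof of Theorem B

We show that the limit in Theorem B is
$$\omega(x)=\begin{cases}\displaystyle\frac{a\,\sigma}{2\sqrt{2\pi}\,h}\int\sqrt{\frac{d(x\nu)}{d\nu}}\;d\nu&\text{if }\kappa(\Gamma)=1\text{ and }\theta<\infty\text{ a.s.},\\[2mm]0&\text{otherwise,}\end{cases}\tag{5.1}$$
with the convention $1/\infty=0$. Thus $\omega>0$ exactly when $\kappa(\Gamma)=1$, $\theta<\infty$, $h<\infty$ and $\sigma>0$.

For example, take simple random walk on the $(q+1)$-regular tree. Then $\kappa=\mu$, $a=4q/(q-1)$, $\sigma=\frac12\log q$ and $h=\sigma\frac{q-1}{q+1}$. Formula (5.1) gives the classical asymptotics
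$$p_{2n}(e,e)\sim\frac{q(q+1)}{(q-1)^2\sqrt\pi}\,\rho^{2n}n^{-3/2}.$$

### 5.1. The case $\theta=\infty$

**Proposition 5.1.** *If $\kappa(\Gamma)=1$ and $\theta=\infty$ almost surely, then $\sqrt\lambda\,B_\lambda\to0$ as $\lambda\to0$.*

*Proof.* By (3.3), it suffices to show that $\alpha\Sigma(\alpha)\to0$. For $y\in\Gamma$ put
$$\Delta(y,\zeta)=\sum_sQ(s)\Big(\sqrt{K_y(s)}-\sqrt{K_\zeta(s)}\Big)^2\le2 .$$
By (4.3), $\int\Delta(y,\zeta)\,d\nu(\zeta)\ge v_0$ for every $y$.

Let $0<\alpha\le\frac12$. For $b,c\ge0$, the weighted AM–GM inequality gives $b^\alpha c^{1-\alpha}\le2\alpha\sqrt{bc}+(1-2\alpha)c$. Equivalently,
$$\alpha b+(1-\alpha)c-b^\alpha c^{1-\alpha}\ge\alpha(\sqrt b-\sqrt c)^2 .$$
Apply this with
$$b=\frac{F(xs)}{F(x)}=K_{x^{-1}}(s),\qquad c=\frac{K_\zeta(xs)}{K_\zeta(x)}=K_{x^{-1}\zeta}(s),$$
and sum against $Q(s)$. The function $w=F^\alpha K_\zeta^{1-\alpha}$ then satisfies
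$$(w-Qw)(x)\ge\alpha\,w(x)\,\Delta(x^{-1},x^{-1}\zeta).$$

In particular $w$ is superharmonic, so $\sum_xG(x)(w-Qw)(x)\le w(e)=1$. Also $w\ge F^{2\alpha}K_\zeta$, by (4.1). Integrate over $\zeta$, use (4.2), and put $y=x^{-1}$. This gives
$$\alpha\sum_yG(y)^2F(y)^{2\alpha}\Psi(y)\le1,\qquad\text{where}\quad\Psi(y)=\int\frac{K_\zeta(y)}{G(y)}\,\Delta(y,\zeta)\,d\nu(\zeta).\tag{5.2}$$

For every $L>0$,
$$\Psi(y)\ge L\big(v_0-2\nu\{\zeta:K_\zeta(y)<LG(y)\}\big).$$
Since $\theta=\infty$ and $\xi$ is independent of $(Z_{-n})$, Fubini's theorem gives $\Psi(Z_{-n})\to\infty$ almost surely. Hence $\Psi(Z_n)\to\infty$ in probability.

Split $\Sigma(\alpha)$ according to whether $\Psi\ge L$. By (5.2), Cauchy–Schwarz and (3.1),
$$\alpha\Sigma(\alpha)\le\frac1L+C\alpha\sum_nr^{\alpha n}\,\mathbb P(\Psi(Z_n)<L)^{1/2}.$$
The last term tends to $0$ with $\alpha$, and $L$ is arbitrary. ∎

### 5.2. The case $\theta<\infty$

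**Proposition 5.2.** *Suppose that $\kappa(\Gamma)=1$ and $\theta<\infty$ almost surely. Fix $t>0$ and let $n=\lfloor t/\sqrt\lambda\rfloor$. As $\lambda\to0$,*
$$\phi_\lambda(Z_n)\longrightarrow e^{-\sqrt2\,ht/\sigma}\qquad\text{in probability.}$$

*Proof.* We may replace $Z_n$ by $x=Z_{-n}$, which has the same law. Run the chain $X$ under $\mathbf P_x^\xi$. For $y>0$, let $\tau(y)$ be the first $k$ with
$$\log K_\xi(X_k)-\log K_\xi(x)\ge y/\sqrt\lambda,$$
and put $J_\lambda(y)=\mathbf E_x^\xi[(1+\lambda)^{-\tau(y)}]$. The point $x^{-1}\xi=\xi\circ T^{-n}$ has law $\nu$. So Lemma 4.3 gives
$$J_\lambda(y)\to e^{-\sqrt2y/\sigma}\qquad\text{in probability.}\tag{5.3}$$

Now fix a typical two-sided path. Then $x\to\eta$, and $\sqrt\lambda\log K_\xi(x)\to-ht$ by (4.4). Fix a finite set $A$. Let $\ell$ be the time of the last visit of $X$ to $A$, and put
$$I_\lambda=\mathbf E_x^\xi\big[(1+\lambda)^{-\ell-1};\ X\text{ visits }A\big].$$
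For $z\in A$, the probability that $\ell=k$ and $X_\ell=z$ equals $Q^k(x,z)$ times a factor independent of $k$. Hence, by Lemma 4.1,
$$I_\lambda=\sum_{z\in A}\mathbf P_x^\xi(X_\ell=z)\,\frac{G_\lambda(x,z)}{G(x,z)}=u_A(x)\phi_\lambda(x)+o(1).\tag{5.4}$$

If $y<ht$ and $\lambda$ is small, the chain cannot visit $A$ before time $\tau(y)$. Thus $I_\lambda\le J_\lambda(y)$.

If $y>ht$, then (4.5) bounds the probability of visiting $A$ at or after time $\tau(y)$ by
$$\frac{e^{-y/\sqrt\lambda}}{K_\xi(x)}\sum_{z\in A}K_\xi(z)\longrightarrow0 .$$
Thus $I_\lambda\ge J_\lambda(y)-(1-u_A(x))-o(1)$.

By (4.6), we can choose $A$ so that $\liminf u_A(x)$ is as close to $1$ as we like. Combining these bounds with (5.4), we get, almost surely,
$$\phi_\lambda(x)\le J_\lambda(y)+o(1)\ \text{ if }y<ht,\qquad\phi_\lambda(x)\ge J_\lambda(y)-o(1)\ \text{ if }y>ht .$$
Apply (5.3) and let $y\to ht$. If $h=\infty$, only the first inequality is needed. ∎

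### 5.3. Conclusion

Put
$$B_\lambda(z)=\sum_xG_\lambda(z,x)G_\lambda(x)=\langle\mathbf 1_z,(1+\lambda-Q)^{-2}\mathbf 1_e\rangle.$$
With $\omega$ defined by (5.1), we claim that
$$\sqrt\lambda\,B_\lambda(z)\longrightarrow\sqrt\pi\,\omega(z)\qquad\text{as }\lambda\to0.\tag{5.5}$$

We have $0\le B_\lambda(z)\le B_\lambda$. So the claim holds if $\kappa(\Gamma)<1$, and by Proposition 5.1 it holds if $\theta=\infty$. Assume now that $\kappa(\Gamma)=1$ and $\theta<\infty$.

Fix $\varepsilon\in(0,1)$ and put $\alpha=\varepsilon\sqrt\lambda$. Lemma 3.1 and (3.2) give $\|(1-F^\alpha)G_\lambda\|_2^2\le C\varepsilon/\sqrt\lambda$. By Cauchy–Schwarz and (3.3), the quantity $\sqrt\lambda B_\lambda(z)$ differs by at most $C\sqrt\varepsilon$ from
$$\sqrt\lambda\sum_xG_\lambda(z,x)G_\lambda(x)F(x)^\alpha=a\int_0^\infty\mathbb E\Big[\frac{G_\lambda(z,Z_n)}{G(Z_n)}\,\phi_\lambda(Z_n)\,F(Z_n)^\alpha\Big]\,dt,\tag{5.6}$$
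where $n=\lfloor t/\sqrt\lambda\rfloor$. The equality uses Proposition 2.3.

The three factors in the expectation behave as follows.

- The first is at most $1/F(z)$. By Lemma 4.1, it equals $K_\xi(z)\phi_\lambda(Z_n)+o(1)$ almost surely.
- The second tends to $e^{-\sqrt2ht/\sigma}$ in probability, by Proposition 5.2.
- The third tends to $e^{-\varepsilon ht}$ in probability. Indeed, (4.4) and $0<\theta<\infty$ give $n^{-1}\log F(Z_{-n})\to-h$.

By (3.1), the integrand is at most $C_z\,r^{\varepsilon t/2}$ for $\lambda\le1$. By dominated convergence, (5.6) tends to
$$\frac{a}{\varepsilon h+2\sqrt2\,h/\sigma}\int K_\zeta(z)\,d\nu(\zeta),$$
which is read as $0$ if $h=\infty$ or $\sigma=0$. Letting $\varepsilon\to0$ proves (5.5).

We finish with a Tauberian argument, as in [GL]. Let $f$ be a finitely supported real function, and let $\varsigma_f$ be its spectral measure for $Q$. The sequence $q_n=\int_{(0,1]}t^n\,d\varsigma_f(t)$ is nonincreasing. By (5.5),
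$$\sqrt\lambda\sum_n(n+1)(1+\lambda)^{-n-2}q_n\longrightarrow\sqrt\pi\,\omega_f,\qquad\text{where}\quad\omega_f=\sum_{x,y}f(x)f(y)\,\omega(x^{-1}y).$$
Karamata's theorem gives $n^{-1/2}\sum_{k\le n}(k+1)q_k\to2\omega_f$. Compare these sums at $n$ and at $(1\pm\varepsilon)n$, and use monotonicity. This gives $n^{3/2}q_n\to\omega_f$. Taking $f=\mathbf 1_e\pm\mathbf 1_x$, we obtain
$$n^{3/2}\big\langle\mathbf 1_x,\,Q^n\mathbf 1_{(0,1]}(Q)\mathbf 1_e\big\rangle\longrightarrow\omega(x).$$

It remains to account for the negative spectrum. If the period is $2$, multiplication by the parity character conjugates $Q$ to $-Q$. The negative spectrum then contributes the same amount as the positive spectrum when $n$ has the parity of $x$.

If the period is $1$, choose an odd $k$ with $c=Q^k(e,e)>0$. The matrix $Q^k-cI$ has nonnegative entries, so
$$|\langle f,(Q^k-cI)f\rangle|\le\langle|f|,(Q^k-cI)|f|\rangle\le(1-c)\|f\|^2 .$$
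Hence $Q^k\ge(2c-1)I$, and $-1$ is not in the spectrum of $Q$. The negative spectrum then contributes an exponentially small term. This proves Theorem B. ∎

## 6. Proof of Theorem D

By (5.5) and Theorem B, it suffices to prove
$$\lambda^{-1}\le CB_\lambda^2\qquad(0<\lambda\le1).\tag{6.1}$$
We slice $\Gamma$ into levels, bound the Green operators between levels in terms of $B_\lambda$, and then sum these bounds.

### 6.1. Geometry

We use two known results.

- The group $\Gamma$ acts acylindrically and non-elementarily on a countable graph $\mathcal X$ that is quasi-isometric to a tree (Balasubramanya [B, Theorem 1.2]). Fix a vertex $p\in\mathcal X$.
- There is a finitely generated nonamenable subgroup $\Lambda<\Gamma$ whose orbit map to $\mathcal X$ is a quasi-isometric embedding, and which is *geometrically separated*. This means that, for each $c$, the intersections of the $c$-neighbourhoods of $\Lambda p$ and $\gamma\Lambda p$ have uniformly bounded diameter over $\gamma\notin\Lambda$. By the main theorem of Maher–Sisto [MS, §2], one can take the product of a random two-generator subgroup with the maximal finite normal subgroup.

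Let $\mu_0$ be a symmetric probability measure whose support is finite and generates $\Lambda$. Fix $S$ as in the theorem, and let $\mu$ be symmetric, admissible and supported in $S$, with $\|\mu-\mu_0\|_1\le\delta$.

In this section, constants depend only on $\mathcal X,p,\Lambda,\mu_0$ and $S$. The spectral radius of $\mu_0$ lies in $(0,1)$, and that of $\mu$ differs from it by at most $\delta$. Apply Lemma 2.1 to the set $\operatorname{supp}\mu_0$. It gives $g\le C$ for all small $\delta$.

Put $d(x,y)=d_{\mathcal X}(xp,yp)$ and $l=\max_{s\in S}d(e,s)$. Define the *level* of $x$ to be $\operatorname{ht}(x)=\lfloor d(e,x)/l\rfloor$. One step of the walk changes the level by at most $1$. Say that $x$ and $y$ are *$j$-connected* if some path with steps in $S$ joins them inside $\{\operatorname{ht}\ge j\}$.

In a quasi-tree, every point of a geodesic is uniformly close to any path with the same endpoints (the bottleneck property; see [B, §2]). So if $x$ and $y$ are $j$-connected, a geodesic $[xp,yp]$ stays at distance at least $lj-C$ from $p$. By hyperbolicity, there is a constant $c$ such that
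$$x,y\text{ are }j\text{-connected}\ \Longrightarrow\ d(x,y)\le l\big(\operatorname{ht}(x)+\operatorname{ht}(y)-2j\big)+c .\tag{6.2}$$

Fix an integer $D$ large enough that the following holds.

> **(Sep)** Let $w,w'$ be $j$-connected points of level $j$. Let $v\in w\Lambda$ and $v'\in w'\Lambda$ be $(j+D)$-connected points of level $j+D$. Then $w\Lambda=w'\Lambda$.

Such a $D$ exists by geometric separation. Indeed, by (6.2), the points $wp$ and $vp$ of $w\Lambda p$ both lie within $c$ of $w'\Lambda p$, and they are at distance at least $l(D-1)$.

Let $N$ be the finite number of $\gamma\in\Lambda$ with $d(e,\gamma)\le2lD+c$.

### 6.2. The Green operator on a strip

For a nonnegative matrix $Y$ indexed by $\Gamma$, write $Y=Y^\bullet+Y^\circ$. The part $Y^\bullet$ keeps the entries $(x,y)$ with $x\Lambda=y\Lambda$, and $Y^\circ$ keeps the others. Thus $\|Q^\circ\|\le C\delta$. Norms of matrices are operator norms on $\ell^2$, and they are monotone on nonnegative matrices.

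Fix $\lambda>0$. Let $\Pi_j$ be the projection onto level $j$. Let $W_j$ be the part of $G_\lambda$ that comes from paths staying in $\{\operatorname{ht}\ge j\}$, and put $M_j=\Pi_jW_j\Pi_j$.

On the strip $U=\{j\le\operatorname{ht}\le j+D\}$, define
$$E=\Pi_{j+D}\,Q\,M_{j+D+1}\,Q\,\Pi_{j+D},\qquad Y=Q|_U+E,\qquad R=\sum_{n\ge0}(1+\lambda)^{-n-1}(Y^\bullet)^n .$$
The matrix $E$ accounts for excursions above the strip. Decomposing paths at their visits to $U$ gives
$$W_j|_U=\sum_{n\ge0}(1+\lambda)^{-n-1}Y^n=\sum_{n\ge0}R\,(Y^\circ R)^n .\tag{6.3}$$

The symmetric matrices $R$ and $M_j^\bullet$ have entries at most $g$. By (6.2), they have at most $N$ nonzero entries in each row. So their norms are at most $Ng\le C$.

**Lemma 6.1.** *If $\delta$ is small enough, then $\|W_j|_U-R\|\le\frac12$ for all $j\ge0$ and all $\lambda>0$.*

*Proof.* Put $\varepsilon(\lambda)=\sup_j\|M_j^\circ\|$. We have $\varepsilon(\lambda)\le1/\lambda$. The function $\varepsilon$ is also continuous on $(0,\infty)$. Indeed, $W_j$ is entrywise monotone in $\lambda$, and the resolvent identity gives
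$$\|W_j(\lambda)-W_j(\lambda')\|\le|\lambda-\lambda'|/(\lambda\lambda').$$

With $M=M_{j+D+1}$, we have entrywise
$$E^\circ\le Q^\circ M^\bullet Q+QM^\bullet Q^\circ+QM^\circ Q.$$
Hence $\|Y^\circ\|\le C\delta+\varepsilon$.

By (Sep), $\Pi_jRE^\circ R\,\Pi_j=0$. Since $R^\circ=0$, formula (6.3) gives entrywise
$$M_j^\circ\le RQ^\circ R+\sum_{n\ge2}R\,(Y^\circ R)^n .$$
So there are constants $C_1$ and $\varepsilon_0>0$ such that $\varepsilon\le C_1(\delta+\varepsilon^2)$ whenever $\delta,\varepsilon\le\varepsilon_0$.

Decrease $\varepsilon_0$ so that $C_1\varepsilon_0\le\frac12$. Then $\varepsilon\le\varepsilon_0$ implies $\varepsilon\le2C_1\delta$. Choose $\delta\le\varepsilon_0$ with $2C_1\delta<\varepsilon_0$. By continuity, starting from large $\lambda$, we get $\varepsilon(\lambda)\le2C_1\delta$ for all $\lambda>0$. Thus $\|Y^\circ\|\le C\delta$, and (6.3) proves the lemma. ∎

Fix such a $\delta$, and let $0<\lambda\le1$. Note that $B_\lambda\ge g_\lambda^2\ge\frac14$.

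### 6.3. Passing between levels

Put $L_{j,k}=\Pi_jW_j\Pi_{j+k}$ and $\beta_k=\sup_j\|L_{j,k}\|\le1/\lambda$. Decomposing paths at their last visit to level $j+k$ gives
$$L_{j,k+1+m}=L_{j,k}\,Q\,L_{j+k+1,m},\qquad\text{and so}\qquad\beta_{k+1+m}\le\beta_k\beta_m .\tag{6.4}$$

**Lemma 6.2.** $\sum_k\beta_k^2\le CB_\lambda$.

*Proof.* Lemma 6.1 gives $\beta_k\le C$ for $k\le D$. For $k>D$, put
$$\widetilde L=\Pi_jR\,\Pi_{j+D}\,Q\,L_{j+D+1,\,k-D-1}.$$
By (6.4) and Lemma 6.1, $\|L_{j,k}-\widetilde L\|\le\frac12\beta_{k-D-1}$. Also $0\le\widetilde L\le L_{j,k}\le G_\lambda$ entrywise.

Suppose that $\widetilde L(w,x)$ and $\widetilde L(w',x)$ are both nonzero. Then $w$ and $w'$ are $j$-connected. There are also points $v\in w\Lambda$ and $v'\in w'\Lambda$ of level $j+D$, both $(j+D)$-connected to $x$. By (Sep) and (6.2), $w\Lambda=w'\Lambda$ and $d(w,w')\le c$. So each column of $\widetilde L$ has at most $N$ nonzero entries.

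By Cauchy–Schwarz and (6.2),
$$\|\widetilde L\|^2\le N\sup_w\sum_x\widetilde L(w,x)^2\le Nb_k,\qquad\text{where}\quad b_k=\sum_{y:\ l(k-1)\le d(e,y)\le lk+c}G_\lambda(y)^2 .$$
Hence
$$\beta_k\le\sqrt{Nb_k}+\tfrac12\beta_{k-D-1}\qquad(k>D).$$
We have $\sum_kb_k\le CB_\lambda$. Take $\ell^2$ norms over $0\le k\le n$, absorb the term with the factor $\frac12$, and let $n\to\infty$. ∎

The last step combines a submultiplicativity argument of Simon–Lieb type with a Haagerup-type factorization.

Let $k$ be the least index with $\beta_k\le\frac12$. Lemma 6.2 gives $k+1\le CB_\lambda$. By (6.4) and Cauchy–Schwarz,
$$\sum_m\beta_m\le2\sum_{m\le k}\beta_m\le2\Big((k+1)\sum_m\beta_m^2\Big)^{1/2}\le CB_\lambda .$$

Put $L=\sum_j\Pi_jW_j=\sum_m\sum_jL_{j,m}$. For fixed $m$, the operators $L_{j,m}$ act between mutually orthogonal subspaces, so $\|\sum_jL_{j,m}\|=\beta_m$. Therefore $\|L\|\le CB_\lambda$.

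Finally, split each path at one of its points of lowest level. This gives, entrywise,
$$G_\lambda\le(1+\lambda)\sum_jW_j\Pi_jW_j=(1+\lambda)L^*L .$$
Since $1$ lies in the spectrum of $Q$, the operator $(1+\lambda-Q)^{-1}$ has norm $1/\lambda$. Hence
$$\lambda^{-1}\le2\|L\|^2\le CB_\lambda^2.$$
This is (6.1), and Theorem D follows. ∎
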